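# Removability is not rectifiability in Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Euclidean space, a compact set of finite codimension-one measure is removable for Lipschitz harmonic functions if and only if it is purely unrectifiable. We show that this theorem fails in every non-abelian Carnot group, and we decide both of its implications in every Heisenberg group $\mathbb H^n$. Pure unrectifiability never implies removability. Removability implies pure unrectifiability if and only if $n\ge2$. For the positive statement we prove that the Riesz transform is $L^2$-bounded on all intrinsic Lipschitz graphs in $\mathbb H^n$, $n\ge 2$. We also show that removability in $\mathbb H^n$ is not a bi-Lipschitz invariant.

## 1. Introduction

Let $\mathbb G$ be a Carnot group with first layer $V_1$, dilations $\delta_r$ and homogeneous dimension $Q\ge3$. An inner product on $V_1$ determines the horizontal gradient $\nabla$, the sub-Laplacian $\mathcal L$ and the Carnot–Carathéodory metric $d$. Put $D=Q-1$, and write $\mathcal H$ for $D$-dimensional Hausdorff measure. On $\mathbb H^n$ we use the standard structure.

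A compact set $E$ is *removable* if every Lipschitz function on a domain containing $E$ that is $\mathcal L$-harmonic off $E$ is $\mathcal L$-harmonic throughout. It is *purely unrectifiable* if $\mathcal H(E\cap\Sigma)=0$ for every codimension-one intrinsic Lipschitz graph $\Sigma$. Such graphs are Ahlfors $D$-regular [FS].

In $\mathbb H^n$ the graphs are described as follows. Use exponential coordinates $(z,t)$, with $z=(x,z')\in\mathbb R\times\mathbb R^{2n-1}$. Let $W=\{x=0\}$, and let $X\in V_1$ be the $x$-direction. Up to a unitary rotation, an intrinsic Lipschitz graph is a set $\Sigma=\Phi(W)$, where $\Phi(w)=w\exp(\phi(w)X)$ and, for some $\lambda<1$,
$$|x(p)-x(q)|\le\lambda\,d(p,q)\qquad(p,q\in\Sigma).\tag{1.1}$$

Let $\Gamma$ be the fundamental solution of $-\mathcal L$. It is positive, smooth off $0$, homogeneous of degree $2-Q$, and invariant under inversion [BLU]. We write
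$$\nu*k(p)=\int k(q^{-1}p)\,d\nu(q),\qquad k^*(p)=k(p^{-1}).$$
With $K=\nabla\Gamma$, the *Riesz transform* and its adjoint are $R\nu=\nu*K$ and $R^*\nu=\nu*K^*$.

### Previous results

In Euclidean space, a compact set with $\mathcal H(E)<\infty$ is removable if and only if it is purely unrectifiable. This form of Vitushkin's conjecture was proved by David and Mattila [DM] in the plane, and by Nazarov, Tolsa and Volberg [NTV1, NTV2] in general. Euclidean removability is also bi-Lipschitz invariant [T2].

The following was known in Carnot groups.

- Chousionis and Mattila [CM], and Chousionis, Magnani and Tyson [CMT], showed that $D$ is the critical dimension and constructed removable self-similar sets of positive measure. The paper [CMT] asks what regularity makes $R$ bounded on $L^2$.
- Boundedness of $R$, and hence non-removability, was proved for graphs with extra regularity. Chousionis, Fässler and Orponen [CFO] and Chousionis, Li and Zhang [CLZ] treat intrinsic $C^{1,\alpha}$ graphs. Fässler and Orponen [FO] assume extra vertical regularity.
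- Chousionis, Li and Young [CLY2] constructed an intrinsic Lipschitz graph in $\mathbb H^1$ on which $R$ is unbounded. They asked whether a compact subset of positive measure of an intrinsic Lipschitz graph can be removable.

To my knowledge, neither implication of the Euclidean theorem had been decided in any non-abelian group.

### New results

**Theorem A.** *Every non-abelian Carnot group, with any sub-Laplacian, contains a non-removable compact set $E$ such that $0<\mathcal H(E)<\infty$ and $\mathcal H(E\cap\Sigma)=0$ for every Ahlfors $D$-regular set $\Sigma$. In particular, $E$ is purely unrectifiable.*

In $\mathbb H^n$, no other bi-Lipschitz invariant condition can replace rectifiability.

**Theorem B.** *For every $n\ge1$ and $\eta>0$, some $(1+\eta)$-bi-Lipschitz homeomorphism of $\mathbb H^n$ maps a removable compact set of finite measure onto a non-removable set.*

A kernel on $\mathbb H^n$ is *horizontally odd* if $k(-z,t)=-k(z,t)$. The components of $K$ have this property. Boundedness of a singular integral always means uniform boundedness of its truncations.

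**Theorem C.** *Let $n\ge2$, and let $\Sigma\subset\mathbb H^n$ be an intrinsic Lipschitz graph. Every horizontally odd kernel that is smooth off $0$ and homogeneous of degree $-D$ defines a bounded singular integral on $L^2(\mathcal H|_\Sigma)$. Consequently, no compact set $E$ with $\mathcal H(E\cap\Sigma)>0$ is removable.*

The last theorem answers the question of [CLY2]. It also shows that $C^{1,\alpha}$ cannot be weakened to $C^1$ in [CFO].

**Theorem D.** *There is an intrinsic Lipschitz graph $\Phi(W)\subset\mathbb H^1$, which is moreover an intrinsic $C^1$ surface, such that the topological disc $\Phi([0,1]^2)$ is removable.*

For compact sets of finite measure, the resulting picture is:

| | $\mathbb R^n$ | $\mathbb H^1$ | $\mathbb H^n$, $n\ge2$ |
|---|---|---|---|
| purely unrectifiable $\Rightarrow$ removable | true | false | false |
| removable $\Rightarrow$ purely unrectifiable | true | false | true |
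| bi-Lipschitz invariance | true | false | false |

We do not decide whether a purely unrectifiable non-removable set can itself be Ahlfors regular.

The mechanism behind Theorem A is that, in a non-abelian group, a body can exert a nonzero net force on itself. We build a Cantor set from such bodies, and orient each one so that its self-force opposes the field accumulated at coarser scales.

### Quoted results

Besides standard facts and the $T1$ theorem on spaces of homogeneous type [DJS], we use the following.

**(F1)** [CMT, Theorem 3.1 and §4]. If $E$ is compact and non-removable and $\mathcal H(E)<\infty$, there is a nonzero measure $\nu=h\mathcal H|_E$, with $h$ bounded, such that $R\nu\in L^\infty(\mathbb G)$. If also $|\nu|(B(p,r))\lesssim r^D$, then the truncations of $R\nu$ are uniformly bounded at all points.

**(F2)** [CFO, CLZ]. Let $\mu\ne0$ be a positive measure with $\mu(B(p,r))\lesssim r^D$ and with compact support of finite $\mathcal H$-measure. If $R$ is bounded on $L^2(\mu)$, then $\operatorname{spt}\mu$ is not removable.

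**(F3)** [CLY1]. For an intrinsic Lipschitz graph in $\mathbb H^n$, the measure $\Phi_*(dw)$ is comparable to $\mathcal H|_\Sigma$. Define
$$\beta(p,r)^2=\inf_P r^{-D-2}\int_{\Sigma\cap B(p,r)}d(q,P)^2\,d\mathcal H(q),$$
where $P$ ranges over vertical hyperplanes. If $n\ge2$, then every ball $B$ of radius $\rho$ satisfies
$$\int_0^\rho\int_{\Sigma\cap B}\beta(p,r)^2\,d\mathcal H(p)\frac{dr}r\lesssim_\lambda\rho^D.\tag{1.2}$$

We also use the standard bounds for a smooth kernel $k$ of degree $-D$. The function $k(q^{-1}p)$ is $O(d(p,q)^{-D})$, and its horizontal gradient in either variable is $O(d(p,q)^{-Q})$. Balls are closed.

## 2. Proof of Theorem A

Until §2.4, assume that no nonzero element of $V_1$ is central.

### 2.1. The self-force

For a smooth, compactly supported probability density $f$, define
$$b(f)=\int f\,Rf=\int f\,R^*f\ \in V_1.$$
In Euclidean space $b(f)=0$, because $K$ is antisymmetric.

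**Lemma 2.1.** *There are $c>0$ and a finite family $\mathcal F$ of smooth probability densities supported in $B(0,1/4)$ with the following property. For every $v\in V_1$, some $f\in\mathcal F$ satisfies $\langle v,b(f)\rangle\le-c|v|$.*

*Proof.* Fix a unit vector $X\in V_1$ and any density $f$ as above. Consider the right translates $f_s(p)=f(p\exp(-sX))$ and their energies $I(s)=\int f_s\,(f_s*\Gamma)>0$. Since $\partial_sf_s=-Xf_s$, the symmetry of $\Gamma$ and integration by parts give
$$I'(s)=2\langle X,b(f_s)\rangle.$$

By a change of variables, $I(s)=\int\Gamma(c_su)\rho(u)\,du$. Here $\rho(u)=\int f(q)f(qu)\,dq$ is bounded and compactly supported, and $c_su=\exp(-sX)u\exp(sX)$. In exponential coordinates, $c_s=e^{-s\operatorname{ad}X}$. This map preserves measure and is polynomial in $s$. Hence $c_su\to\infty$ unless $u$ lies in the proper subspace $\ker\operatorname{ad}X$.

Split $\Gamma=\min(\Gamma,M)+(\Gamma-M)_+$. The contribution of the first term to $I(s)$ tends to $0$ as $s\to\infty$, by dominated convergence. That of the second is at most $\|\rho\|_\infty\|(\Gamma-M)_+\|_1$, which is small for large $M$. Thus $I(s)\to0$, and so $\langle X,b(f_s)\rangle<0$ for some $s$.

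Dilating a density multiplies $b$ by a positive constant, so we can arrange the support condition. Compactness of the unit sphere of $V_1$ finishes the proof. ∎

### 2.2. Discretization

Let $f\in\mathcal F$ and $0<\varepsilon<1/100$. Choose a maximal $\varepsilon$-separated set of points $\xi$, and a Borel partition of $\mathbb G$ into cells with $B(\xi,\varepsilon/3)\subset S_\xi\subset B(\xi,\varepsilon)$. Keep only the finitely many $\xi$ for which $\pi_\xi:=\int_{S_\xi}f>0$. Note that $\pi_\xi\lesssim\varepsilon^Q$.

**Lemma 2.2.** *Let $\lambda_\xi$ be positive measures of mass $\pi_\xi$ supported in $B(\xi,\varepsilon/10)$. For $k\in\{K,K^*\}$ and every $p$,*
$$\sum_{\xi:\ d(p,\xi)>\varepsilon/5}\lambda_\xi*k(p)=f*k(p)+O(\sqrt\varepsilon).$$

*Proof.* There are $O(1)$ cells with $d(p,\xi)\le10\varepsilon$. Each contributes $O(\varepsilon^{Q-D})=O(\varepsilon)$ to either side. For every other cell, the two contributions differ by $O(\varepsilon^{Q+1}d(p,\xi)^{-Q})$. These errors sum to $O(\varepsilon\log(1/\varepsilon))$. ∎

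At most one $\xi$ is omitted from the sum. The functions $f*k$ are smooth and bounded.

### 2.3. The Cantor set

Fix $\Lambda\ge2$. Choose $\kappa>0$ small, then $\varepsilon_0\ll\kappa$ small, and put $\varepsilon_j=2^{-j}\varepsilon_0$. We construct generations $\mathcal B_j$ of balls $B=B(x_B,r_B)$. Each ball carries a mass $m_B$ and a vector $v_B\in V_1$ with $|v_B|<1$. Its density and radius are defined by
$$\theta_B=\kappa(1-|v_B|^2),\qquad m_B=\theta_Br_B^D.$$
The root $B_0$ has centre $0$, mass $1$ and vector $0$.

Given $B\in\mathcal B_j$, choose $f_B\in\mathcal F$ with
$$\langle v_B,b(f_B)\rangle\le-c|v_B|,\tag{2.1}$$
and discretize it with $\varepsilon=\varepsilon_j$. Each retained point $\xi$ gives a child $B'$, with
$$x_{B'}=x_B\delta_{r_B}\xi,\qquad m_{B'}=\pi_\xi m_B,\qquad v_{B'}=v_B+\theta_BRf_B(\xi).$$
Then
$$\frac{\theta_{B'}}{\theta_B}=1-2\kappa\langle v_B,Rf_B(\xi)\rangle-\kappa\theta_B|Rf_B(\xi)|^2\in[\tfrac12,2].\tag{2.2}$$
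In particular $|v_{B'}|<1$. Also $r_{B'}/r_B\lesssim\varepsilon_j^{Q/D}$. Since $Q>D$, for small $\varepsilon_0$ we have $\Lambda r_{B'}\le\varepsilon_jr_B/10$. The balls $\Lambda B'$ are therefore disjoint and contained in $\frac12B$.

Let $E=\bigcap_j\bigcup_{B\in\mathcal B_j}B$, and let $\mu$ be the probability measure on $E$ with $\mu(B)=m_B$.

**Lemma 2.3.** $\displaystyle\sup_j\sum_{B\in\mathcal B_j}m_B\theta_B^{-2}<\infty$.

*Proof.* We have $\sum_\xi\pi_\xi Rf_B(\xi)=b(f_B)+O(\varepsilon_0)$. So (2.2) gives
$$\sum_{B'\text{ child of }B}\frac{m_{B'}}{m_B}\theta_{B'}^{-2}=\theta_B^{-2}\bigl(1+4\kappa\langle v_B,b(f_B)\rangle+O(\kappa^2)\bigr).$$
If $|v_B|\ge1/2$, this is at most $(1-c\kappa)\theta_B^{-2}$, by (2.1) and the smallness of $\kappa$. If $|v_B|<1/2$, every child has $\theta_{B'}\ge3\kappa/8$. The sums $A_j$ in the statement thus satisfy $A_{j+1}\le(1-c\kappa)A_j+8\kappa^{-2}$. ∎

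We next rescale Lemma 2.2. Let $B\in\mathcal B_j$ and $k\in\{K,K^*\}$. Let $\lambda$ be any positive measure carried by the children of $B$ and giving each child $B'$ the mass $m_{B'}$. If $B'$ corresponds to $\xi$, then
$$(\lambda|_{B\setminus B'})*k(p)=\theta_B\,(f_B*k)(\xi)+O(\sqrt{\varepsilon_j})\qquad(p\in2B').\tag{2.3}$$
If $p$ lies in the double of no child, then
$$|\lambda*k(p)|\lesssim1.\tag{2.4}$$
Indeed, the child omitted in Lemma 2.2, if there is one, contributes $O(m_{B'}r_{B'}^{-D})=O(\kappa)$.

**Lemma 2.4.** *$R\mu$ is bounded on $\mathbb G\setminus E$.*

*Proof.* This is clear outside $2B_0$. For $p\in2B_0\setminus E$, let $B_0\supset\dots\supset B_j$ be the maximal chain of balls whose doubles contain $p$. Apply (2.3) to each $B_i\setminus B_{i+1}$, and (2.4) to $B_j$. This gives
$$R\mu(p)=\sum_{i<j}\bigl(v_{B_{i+1}}-v_{B_i}+O(\sqrt{\varepsilon_i})\bigr)+O(1)=v_{B_j}+O(1).\qquad∎$$

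The set $E$ is Haar-null, since $\sum_{B\in\mathcal B_j}r_B^D$ is bounded by Lemma 2.3. Hence $u=\mu*\Gamma$ has bounded distributional horizontal gradient. It therefore has a Lipschitz representative, and $\mathcal Lu=-\mu$.

### 2.4. Conclusion in an arbitrary non-abelian group

Split off the central part of $V_1$ orthogonally. This gives $\mathbb G=\mathbb G_0\times\mathbb R^l$ and $\mathcal L=\mathcal L_0+\Delta$, where $l\ge0$ and $\mathbb G_0$ satisfies our earlier assumption. Construct $E,\mu,u$ in $\mathbb G_0$, whose homogeneous dimension we call $Q_0$. Put $\widehat E=E\times[0,1]^l$, and let $\widehat\mu=\mu\times dy$ on $\widehat E$.

*Non-removability.* Choose $\chi\in C_c^\infty(\mathbb G_0\times(0,1)^l)$ with $\chi\widehat\mu\ne0$. Then $\mathcal L(\chi u)=-\chi\widehat\mu+F$, with $F$ bounded and compactly supported. The function $\chi u+F*\Gamma$ is Lipschitz on $\mathbb G$, and its sub-Laplacian is $-\chi\widehat\mu$. So $\widehat E$ is not removable.

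*Finite measure.* For large $j$ and each $B\in\mathcal B_j$, partition $[0,1]^l$ into cubes $I$ of side comparable to $r_B$. Then
$$\operatorname{diam}(B\times I)^D\lesssim\theta_B^{-1}\widehat\mu(B\times I).$$
Sum over the boxes that meet a compact set $A\subset\widehat E$. Apply Cauchy–Schwarz and Lemma 2.3, and let $j\to\infty$. We obtain
$$\mathcal H(A)\lesssim\widehat\mu(A)^{1/2}.\tag{2.5}$$
Thus $\mathcal H(\widehat E)<\infty$, and $\mathcal H|_{\widehat E}\ll\widehat\mu$ by inner regularity. By (F1), $\mathcal H(\widehat E)>0$.

*Unrectifiability.* Let $\Sigma$ be Ahlfors $D$-regular, and let $j$ be large. By regularity, the part of $B\times I$ within distance $2\varepsilon_jr_B$ of $\Sigma$ has Haar measure $O_\Sigma(\varepsilon_jr_B^Q)$.

Let $B'$ be a child of $B$, with rescaled cell $S=x_B\delta_{r_B}S_\xi$. Then $m_{B'}\lesssim m_Br_B^{-Q_0}|S|$. If $B'\times\{y\}$ meets $\Sigma$, then all of $S\times\{y\}$ lies within $2\varepsilon_jr_B$ of $\Sigma$. Summing over the children and integrating in $y$ gives
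$$\widehat\mu(\Sigma\cap(B\times I))\lesssim_\Sigma\varepsilon_j\widehat\mu(B\times I).$$
Hence $\widehat\mu(\Sigma)=0$, and therefore $\mathcal H(\widehat E\cap\Sigma)=0$. This proves Theorem A. ∎

## 3. Proof of Theorem B

The maps $(z,t)\mapsto(Oz,t)$, $O\in U(n)$, are isometric automorphisms of $\mathbb H^n$ that preserve $\Gamma$. Hence $b(f\circ O^{-1})=Ob(f)$.

Fix one density $f$ from Lemma 2.1 with $b=b(f)\ne0$, and one discretization of $f$ for each $\varepsilon_j$. The group $U(n)$ is transitive on the unit sphere. We may therefore run §2.3 with densities $f_B=f\circ O_B^{-1}$ and the correspondingly rotated discretizations, taking $O_{B_0}=\mathrm{Id}$. All constants remain uniform. We obtain a non-removable set $E$ with centres
$$x_{B'}=x_B\delta_{r_B}(O_B\xi).$$

Define $E^\flat$ and $\mu^\flat$ using the same tree, masses and radii, but with the rotations left out:
$$x^\flat_{B'}=x^\flat_B\delta_{r_B}\xi.$$
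Lemma 2.3 and (2.5) remain valid for $E^\flat$. So does (2.3), with $f_B=f$.

### 3.1. The two sets are bi-Lipschitz equivalent

We first show that there is $\Lambda=\Lambda(\eta,n)$ with the following property. For every $O\in U(n)$, some contact diffeomorphism $T_O$ equals $O$ on $B(0,1)$, equals the identity outside $B(0,\Lambda)$, and changes the lengths of horizontal vectors by a factor in $[(1+\eta)^{-1},1+\eta]$.

Write $O=e^{NA}$, with $A$ skew-Hermitian and $\|A\|\le\pi/N$. The rotations $e^{sA}$ are generated by a contact vector field. Multiply its contact Hamiltonian [KR] by a fixed cutoff that equals $1$ near $B(0,1)$ and is supported inside $B(0,2)$. The time-one map $\Psi$ of the new field equals $e^A$ on $B(0,1)$ and the identity outside $B(0,2)$. As $N\to\infty$ it tends to the identity in $C^1$, uniformly in $O$.

Now compose the maps $\delta_{2^i}\Psi\delta_{2^{-i}}$, $0\le i<N$. They all preserve the dyadic annuli, and on each annulus at most one of them is not a rotation. For large $N$ the composition is the required $T_O$, with $\Lambda=2^N$.

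Use this $\Lambda$ in the construction. We define contact diffeomorphisms $F_j$, starting from the identity, such that
$$F_j(p)=x_B\,O_B\bigl((x_B^\flat)^{-1}p\bigr)\qquad(p\in B^\flat,\ B\in\mathcal B_j).$$
For a child $B'$ of $B$, the map $F_j$ sends $\Lambda B'^\flat$ onto $\Lambda B'$. In coordinates centred at these two balls and scaled by $r_{B'}$, it is the rotation $O_B$. Replace it there by $O_B\circ T_{O_B^{-1}O_{B'}}$. Doing this for all children defines $F_{j+1}$.

Each modification takes place where the previous map was an isometry, so every $F_j$ is $(1+\eta)$-bi-Lipschitz. The maps and their inverses converge uniformly. The limit is a $(1+\eta)$-bi-Lipschitz homeomorphism that takes $E^\flat$ onto $E$.

### 3.2. The set $E^\flat$ is removable

We drop the superscript $\flat$. Suppose that the set is not removable, and take $\nu$ from (F1). By (2.5), $\nu\ll\mu$.

For $q\in E$, let $\theta_i(q)$ be the density of its ball of generation $i$. Let $\xi_i(q)$ be the point $\xi$ that labels the child of that ball containing $q$. Let $\mu_j$ be the measure that spreads the mass $m_B$ uniformly over each $B\in\mathcal B_j$.

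Fix a ball $A$ of the construction. For large $j$ and $q\in E$, (2.3) gives
$$R^*(\mu_j|_A)(q)=1_A(q)\sum_{i<j}\theta_i(q)R^*f(\xi_i(q))+O_A(1).$$
Here the last ball containing $q$ contributes $O(\theta_j(q))$. By Fubini's theorem, the $\nu$-integral of the left side equals $\int_AR\nu\,d\mu_j$, which is bounded by $\|R\nu\|_\infty$.

With respect to $\mu$, the conditional mean of $R^*f(\xi_i)$ given generation $i$ is $b+O(\varepsilon_i)$. The sum above is therefore
$$b\sum_{i<j}\theta_i+M_j+O(1),$$
where $M_j$ is a martingale with bounded increments. The functions $M_j/j$ are uniformly bounded and tend to $0$ in $L^2(\mu)$. Hence they tend to $0$ in $L^1(|\nu|)$.

Let $\Theta$ be a weak-$*$ subsequential limit of $j^{-1}\sum_{i<j}\theta_i$ in $L^\infty(\mu)$. Dividing by $j$ and using $b\ne0$, we get $\int_A\Theta\,d\nu=0$ for every $A$. So $\Theta\nu=0$.

On the other hand, for any Borel set $S$, Lemma 2.3 gives
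$$\mu(S)^2\le\int_S\theta_i\,d\mu\int\theta_i^{-1}\,d\mu\lesssim\int_S\theta_i\,d\mu.$$
Thus $\int_S\Theta\,d\mu\gtrsim\mu(S)^2$, and $\Theta>0$ $\mu$-almost everywhere. It follows that $\nu=0$, a contradiction. ∎

## 4. Proof of Theorem C

The hypothesis $n\ge2$ is used only through (1.2), so the proof also applies to graphs in $\mathbb H^1$ that satisfy (1.2). Put $\mu=\Phi_*(dw)$, $Z=\partial_t$ and $\Pi(p)=p\exp(-x(p)X)\in W$.

The set $\Pi(B(p,r))$ is the image of $\Pi(B(0,r))$ under the map $w\mapsto\Pi(pw)$. This map preserves Lebesgue measure and translates $z'$.

### 4.1. Approximating planes

Let $r_j=2^{-j}$, and let $(p_a)_{a\in N_j}$ be a maximal $r_j$-separated subset of $\Sigma$. For $a\in N_j$ put $r_a=r_j$ and $B_a=B(p_a,100r_a)$. Call $a$ and $b$ *neighbours* if their generations differ by at most one and $d(p_a,p_b)\le10\max(r_a,r_b)$.

If $p\in B_a$ and $p\exp(sX)\in\Sigma$, then (1.1) gives $|s|-100r_a\le\lambda(100r_a+|s|)$. Hence $\Phi(\Pi(B_a))\subset B(p_a,Ar_a)$ for some $A=A(\lambda)$. Put $\beta_a=\beta(p_a,Ar_a)\lesssim1$. Discretizing (1.2) gives
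$$\sum_{r_a\le r,\ p_a\in B(p,r)}\beta_a^2r_a^D\lesssim r^D.\tag{4.1}$$

**Lemma 4.1.** *There are functions $h_a=x-\sigma_a\cdot z'-c_a$, with $|\sigma_a|\lesssim1$, such that*
$$\int_{\Pi(B_a)}|h_a\circ\Phi|^2\,dw\lesssim\beta_a^2r_a^{D+2}.\tag{4.2}$$
*If $\mu_a$ is the measure $dz'dt$ on $\{h_a=0\}$ and $\psi$ is supported in $B_a$, then*
$$\Bigl|\int\psi\,d(\mu-\mu_a)\Bigr|\lesssim\operatorname{Lip}(\psi)\,\beta_ar_a^{D+1}.\tag{4.3}$$
*Neighbours satisfy $|\sigma_a-\sigma_b|\lesssim\beta_a+\beta_b$.*

*Proof.* Let $(\nu_1,\nu')$ be the unit normal of a minimizing plane for $\beta_a$. By Chebyshev's inequality, half of the $\mu$-mass of $B(p_a,r_a)$ lies within $C\beta_ar_a$ of this plane. On that portion, $\nu'\cdot z'$ ranges over an interval of length $O((\beta_a+|\nu_1|)r_a)$. If $|\nu_1|\le1/2$, the projection of that portion therefore has measure $O((\beta_a+|\nu_1|)r_a^D)$. Since it also has measure $\gtrsim r_a^D$, we get $\beta_a+|\nu_1|\gtrsim1$.

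If $|\nu_1|\gtrsim1$, use the minimizing plane. If $\beta_a\gtrsim1$, use $h_a=x-x(p_a)$. In both cases (4.2) holds.

The measure $\mu_a$ is the image of $dw$ under the graph map $\Phi_a$ of the plane, and $d(\Phi(w),\Phi_a(w))=|h_a(\Phi(w))|$. This gives (4.3). Finally, $h_a-h_b$ is an affine function of $z'$ whose $L^2$ norm on $\Pi(B(p_a,r_a))$ is controlled by (4.2). Equivalence of norms on affine functions gives the last claim. ∎

### 4.2. Decomposing the kernel

We may assume that $k$ is either even or odd in $t$. In the *even case* $k^*=-k$, and in the *odd case* $k^*=k$. Using smooth cutoffs that are radial in the Korányi norm, write
$$k=\sum_jk_j,\qquad k_j=r_j^{-D}k_0\circ\delta_{1/r_j}.$$
Here $k_0$ is smooth, is supported in $B(0,1)\setminus\{0\}$, and has the symmetries of $k$.

In the even case put $\ell_0=k_0$. In the odd case put $\ell_0(z,t)=\int_{-\infty}^tk_0(z,s)\,ds$. In both cases $\ell_0$ is smooth, horizontally odd and compactly supported. By shrinking the cutoffs we may assume that it too is supported in $B(0,1)$. Define $\ell_j$ by the same scaling. Then $k_j=\ell_j$ in the even case, and $k_j=r_j^2Z\ell_j$ in the odd case. Moreover,
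$$\mu_a*\ell_j=G_{\sigma_a}(h_a/r_j),\qquad G_\sigma(s)=\int\ell_0(s+\sigma\cdot z',z',t)\,dz'dt,$$
and $G_\sigma$ is smooth and odd.

We can arrange that $G_\sigma'(0)=0$ for every $\sigma$.

- In the even case, replace $k_j$ by $2k_j-k_{j+1}$. This replaces $G_\sigma(s)$ by $2G_\sigma(s)-G_\sigma(2s)$.
- In the odd case, replace $k_j$ by $2k_{j+1}-k_j$. This replaces $G_\sigma(s)$ by $\frac12G_\sigma(2s)-G_\sigma(s)$.

The sum $\sum k_j$ is unchanged, and now $G_\sigma(s)=O(s^2)$.

Put $u_j=\mu*\ell_j$ and $f_j=\mu*k_j$. For $a\in N_j$ put $e_a=(\mu-\mu_a)*\ell_j$. By (4.3), on $B(p_a,3r_a)$ we have
$$u_j=G_{\sigma_a}(h_a/r_a)+e_a,\qquad|\nabla^ie_a|\lesssim_i\beta_ar_a^{-i}\quad(i\ge0).\tag{4.4}$$
The first term is annihilated by $Z$. By (4.2), its $L^1(\mu)$ norm on this ball is $O(\beta_a^2r_a^D)$.

### 4.3. The testing estimate

**Proposition 4.2.** *If $B$ is centred on $\Sigma$ and has radius $r_{j_0}$, then for all $j_1\ge j_0$,*
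$$\int_B\Bigl|\sum_{j=j_0}^{j_1}f_j\Bigr|\,d\mu\lesssim\mu(B).$$

*Proof.* We pair the sum with a function $g$ supported in $B$, with $|g|\le1$.

For each $j$ choose smooth functions $\eta_a\ge0$, $a\in N_j$, that sum to $1$ near $\Sigma$ and satisfy
$$\operatorname{spt}\eta_a\subset B(p_a,3r_a),\qquad|\nabla^i\eta_a|\lesssim_ir_a^{-i},\qquad\int\eta_a\,d\mu\approx r_a^D.$$
Let $g_a$ be the mean of $g$ with respect to $\eta_a\mu$, and put $P_jg=\sum_{a\in N_j}g_a\eta_a$. All sums below involve only indices with $r_a\le r_{j_0}$ and $p_a\in100B$.

Define
$$\gamma_a=r_a^{-D}\sup\Bigl\{\Bigl|\int g\psi\,d\mu\Bigr|:\ \operatorname{spt}\psi\subset B_a,\ \operatorname{Lip}\psi\le r_a^{-1},\ \int\psi\,d\mu=0\Bigr\}.$$
Test functions of this kind are used in [NTV1]. If $r_b\le r_a$, two of them satisfy $|\int\psi_a\psi_b\,d\mu|\lesssim(r_b/r_a)r_b^D$, and the integral vanishes unless $B_a$ meets $B_b$. Schur's test with weights $r_a^{D/2}$ shows that the Gram matrix of the functions $r_a^{-D/2}\psi_a$ is bounded. Hence $\sum\gamma_a^2r_a^D\lesssim\|g\|_2^2$.

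For the $O(1)$ relevant indices of generation $j_0$, replace $\gamma_a$ by $\max(\gamma_a,1)$. Together with (4.1), we have
$$\sum_a(\beta_a^2+\gamma_a^2)r_a^D\lesssim\mu(B).\tag{4.5}$$
Also $|g_a-g_b|\lesssim\gamma_a$ for neighbours $a,b$.

*Step 1: replacing $g$ by $P_jg$.* By (4.4), on $\operatorname{spt}\eta_a$ we have $f_j=e+O(h_a^2/r_a^2)$, where $e$ is $e_a$ or $r_a^2Ze_a$. Let $\bar e$ be the mean of $e$ with respect to $\eta_a\mu$. Then
$$\int(g-g_a)\eta_ae\,d\mu=\int g\,\eta_a(e-\bar e)\,d\mu=O(\beta_a\gamma_ar_a^D).$$
Therefore
$$\Bigl|\int(g-P_jg)f_j\,d\mu\Bigr|\lesssim\sum_{a\in N_j}(\beta_a\gamma_a+\beta_a^2)r_a^D.$$
By (4.5), it remains to bound $\sum_j|\int(P_jg)f_j\,d\mu|$.

*Step 2: the odd case.* With $r=r_j$, write
$$\int(P_jg)f_j\,d\mu=\sum_{a\in N_j}g_a\int r^2Z(\eta_au_j)\,d\mu-\int r^2(ZP_jg)\,u_j\,d\mu.$$
On $\Sigma\cap B(p_a,r)$ we have $r^2ZP_jg=\sum_b(g_b-g_a)r^2Z\eta_b=O(\gamma_a)$. By (4.4), the last integral is therefore $O(\sum_a\beta_a\gamma_ar^D)$.

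For the first sum, note that
$$r^2Z(\eta_au_j)=r^2Z(\eta_ae_a)+r^2(Z\eta_a)\,G_{\sigma_a}(h_a/r).$$
The first function on the right has zero $\mu_a$-integral and Lipschitz constant $O(\beta_a/r)$. Its $\mu$-integral is thus $O(\beta_a^2r^D)$, by (4.3). The second function satisfies the same bound, by (4.2). Now sum using (4.5).

*Step 3: the even case.* This step adapts the quasiorthogonality idea of [T1]. On $\Sigma$ we have $P_jg=\sum_{i=j_0}^j\sum_{a\in N_i}\psi_a$, where $\psi_a=g_a\eta_a$ if $i=j_0$, and otherwise
$$\psi_a=\eta_a\sum_{b\in N_{i-1}}(g_a-g_b)\eta_b.$$
These functions satisfy $|\nabla^m\psi_a|\lesssim\gamma_ar_a^{-m}$ for $m\le2$. We claim that, for $a\in N_i$ and $j\ge i$,
$$\Bigl|\int\psi_af_j\,d\mu\Bigr|\lesssim\gamma_a2^{i-j}\sum_{l=i}^j\ \sum_{b\in N_l,\ p_b\in B(p_a,5r_i)}\beta_br_l^D.\tag{4.6}$$

To prove this, normalize $\gamma_a=1$ and write $\psi=\psi_a$. By antisymmetry,
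$$2\int\psi f_j\,d\mu=\iint F_p(q)\,d\mu(q)\,d\mu(p),\qquad F_p(q)=(\psi(p)-\psi(q))k_j(q^{-1}p).$$
The function $F_p$ is supported in $B(p,r_j)$ and has Lipschitz constant $O(r_j^{-D}/r_i)$. It vanishes unless $p\in B(p_a,4r_i)$.

Let $V$ be the subgroup $\{x=\sigma_a\cdot z'\}$, with measure $dv=dz'dt$, and put
$$\Psi(p)=\int_V(\psi(p)-\psi(pv))k_j(v^{-1})\,dv.$$
For $p\in\Sigma\cap B(p_a,4r_i)$ choose $b_l\in N_l$ with $d(p,p_{b_l})\le r_l$, for $i\le l\le j$, and put $b=b_j$. First compare $\mu$ with $\mu_b$ by (4.3). Then compare the plane $\{h_b=0\}$ with $pV$ in the same way. Over $\Pi(B(p,r_j))$, their graph functions differ by at most $|h_b(p)|+r_j|\sigma_a-\sigma_b|$. Thus
$$\Bigl|\int F_p\,d\mu-\Psi(p)\Bigr|\lesssim2^{i-j}\Bigl(\beta_b+\frac{|h_b(p)|}{r_j}+|\sigma_a-\sigma_b|\Bigr).$$
Lemma 4.1 gives $|\sigma_a-\sigma_b|\lesssim\beta_a+\sum_l\beta_{b_l}$. Integrating in $p$ and using (4.2), we see that this error is bounded by the right side of (4.6).

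It remains to estimate $\int\Psi\,d\mu$. Since $G_{\sigma_a}(0)=0$, we have
$$\int\Psi\,d\mu_a=2\int\psi\,(\mu_a*k_j)\,d\mu_a=0.$$
For a unit horizontal left-invariant field $Y$, the group law gives $Y_p[\psi(pv)]=(Y\psi)(pv)+O(d(0,v))(Z\psi)(pv)$. Hence $\operatorname{Lip}\Psi\lesssim r_j/r_i^2$. By (4.3), $|\int\Psi\,d\mu|\lesssim2^{i-j}\beta_ar_i^D$. This proves (4.6).

Summing (4.6) over $j$, $a$ and $i$ gives at most a constant times
$$\sum_{i\le l}2^{i-l}\sum_{a\in N_i}\ \sum_{b\in N_l,\ p_b\in B(p_a,5r_i)}(\gamma_a^2+\beta_b^2)r_l^D.$$
For fixed $a$ and $l$, the weights $r_l^D$ sum to $O(r_i^D)$. For fixed $b$ and $i$, there are $O(1)$ choices of $a$. By (4.5), the total is $O(\mu(B))$. ∎

### 4.4. Conclusion

For a finite interval $I\subset\mathbb Z$, let $Tg=\sum_{j\in I}(g\mu)*k_j$. These operators have uniform standard kernel estimates, and $T^*=\pm T$.

Let $B$ be centred on $\Sigma$ with radius $r_{j_0}$. Since $\operatorname{Lip}f_j\lesssim r_j^{-1}$, the terms of $T1$ with $j<j_0$ have total oscillation $O(1)$ on $B$. The remaining terms are controlled by Proposition 4.2. So $\|T1\|_{BMO}\lesssim1$.

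If $\psi$ is a normalized Hölder bump on $B$, then on $\Sigma\cap B$
$$T\psi=\psi\sum_{j\in I,\ j\ge j_0}f_j+O(1).$$
Proposition 4.2 therefore also gives weak boundedness.

The $T1$ theorem now bounds $T$ on $L^2(\mu)$, uniformly in $I$. Sharp annular truncations differ from these operators by terms dominated by the Hardy–Littlewood maximal function. This proves the first assertion of Theorem C.

If $E$ is compact and $\mathcal H(E\cap\Sigma)>0$, apply (F2) to $\mathcal H|_{E\cap\Sigma}$. By (F1), there is then a globally Lipschitz potential that is harmonic off $E$ but not everywhere. So $E$ is not removable. ∎

## 5. Proof of Theorem D

We add corrugations at widely separated scales. As in the constructions of [NY] and [CLY2], a corrugation of relative height $\beta$ changes the intrinsic gradient by only $O(\beta^2)$. Along with the surface, we build test functions that annihilate every possible density $h$ in (F1).

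### 5.1. Coordinates

In this section we use the group law
$$(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+xy'),$$
so that $X=\partial_x$. The exponential coordinates are $(x,y,\tau)$, where $\tau=t-xy/2$. With $N=((x^2+y^2)^2+16\tau^2)^{1/4}$, the function $\Gamma$ is a multiple of $N^{-2}$. Hence $X\Gamma$ is a nonzero multiple of
$$k=\frac{x(x^2+y^2)-4y\tau}{N^6}.$$
Put $k^\delta=k\,\chi(N/\delta)$, where $\chi$ is smooth, vanishes on $[0,\frac12]$, and equals $1$ on $[1,\infty)$.

For $w=(y,t)$, the graph map is $\Phi(w)=(\phi(w),y,t)$. The intrinsic gradient is $\nabla^\phi\phi=\phi_y+\phi\phi_t$. We have
$$\Phi(w)^{-1}\Phi(w')=(\phi(w')-\phi(w),\eta,\zeta)\quad\text{for}\quad w'=(y+\eta,\ t+\phi(w)\eta+\zeta).\tag{5.1}$$
Write $\varrho=|\eta|+|\zeta|^{1/2}$. Then $N(x,\eta,\zeta)\approx|x|+\varrho$, and $\{\varrho<r\}$ has area comparable to $r^3$.

We recall why a small intrinsic gradient gives (1.1). Suppose that $\phi\in C_c^\infty$ and $|\nabla^\phi\phi|\le s_0\le1$. The solutions of $\gamma'=\phi(y,\gamma)$ do not cross, and they satisfy $|\gamma''|\le s_0$. A nonnegative difference $\Delta$ of two solutions therefore satisfies $|\Delta'|\le2\sqrt{s_0\Delta}$. This means that
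$$|\phi(y,t)-\phi(y,t')|\le2\sqrt{s_0|t-t'|}.$$
Moving from $w$ along a solution and then vertically to $w'$ gives $|\phi(w')-\phi(w)|\lesssim\sqrt{s_0}\,\varrho$. For small $s_0$ this is (1.1), and (1.1) passes to uniform limits.

Define
$$T_\phi^\delta g(w)=\int k^\delta(\Phi(w)^{-1}\Phi(w'))\,g(w')\,dw'.$$
For every $\sigma$, the function $k^\delta(\sigma\eta,\eta,\zeta)$ is odd in $\eta$. Also $|Xk^\delta|\lesssim\varrho^{-4}$. This gives the following cancellation principle, uniformly in the truncation.

**(C)** *If $x(\eta,\zeta)=\sigma\eta+O(\varrho^2)$ and $G(\eta,\zeta)=G(0)+O(\varrho)$, then the $\eta$-even part of $k^\delta(x,\eta,\zeta)G$ is $O(\varrho^{-2})$ near $0$.*

In particular, for $\phi,g\in C_c^\infty$, the limit $T_\phi g=\lim_{\delta\to0}T^\delta_\phi g$ exists locally uniformly.

### 5.2. A periodic model

For $|s|,|a|\le1$ and $\theta\in\mathbb R$, put
$$\theta'=\theta+\zeta+a\eta\cos\theta-\tfrac12s\eta^2,\qquad x=s\eta+a(\cos\theta'-\cos\theta).\tag{5.2}$$
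Define
$$A(s,a,\theta)=\int k(x,\eta,\zeta)\,d\eta\,d\zeta,\qquad B(s,a,\theta)=\int k(x,\eta,\zeta)\cos\theta'\,d\eta\,d\zeta.$$
These integrals are understood as limits, with $k$ replaced by $k^\delta-k^M$, as $\delta\to0$ and $M\to\infty$. A bar denotes the mean over $\theta\in[0,2\pi]$.

**Lemma 5.1.** *The limits exist uniformly, so $A$ and $B$ are continuous. Moreover,*
$$|A|\lesssim|a|,\qquad\overline A=0,\qquad\overline B=a\,q(s,a),$$
*where $q$ is continuous and $q(0,0)>0$.*

*Proof.* For $\varrho\le1$ we have $x=(s-a^2\sin\theta\cos\theta)\eta+O(|a|\varrho^2)$. Everywhere we have $x=s\eta+O(|a|)$. So the $\eta$-even part of the integrand of $A$ is
$$O\bigl(|a|\min(\varrho^{-2},\varrho^{-4})\bigr).\tag{5.3}$$
This gives the convergence and the bound for $A$.

For $B$, use (C) near $0$. Near infinity, replace $x$ by $s\eta$, at a cost of $O(\varrho^{-4})$. Then integrate by parts in $\zeta$, which leaves an integrand that is $O(\varrho^{-5})$.

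The substitution $(\theta,\eta)\mapsto(\theta+\pi,-\eta)$ changes the sign of $x$. Thus $A(s,a,\theta+\pi)=-A(s,a,\theta)$, and $\overline A=0$.

To compute $\overline B$, use $(\theta,\theta',\eta)$ as variables. The point $(x,\eta,\zeta)$ has third exponential coordinate
$$\theta'-\theta-\tfrac12a\eta(\cos\theta+\cos\theta').$$
The substitution $(\theta,\theta',\eta)\mapsto(\theta',\theta,-\eta)$ therefore replaces this point by its inverse. The integrand is invariant under a simultaneous shift of $\theta$ and $\theta'$ by $2\pi$. Applying Fubini's theorem to the truncated integrals gives
$$\overline B=\overline{A^*\cos\theta},$$
where $A^*$ is defined like $A$, with $k^*$ in place of $k$.

Estimate (5.3) holds for $k^*$ as well. By dominated convergence, $A^*/a$ extends continuously to $a=0$, with value $\int Xk^*(s\eta,\eta,\zeta)(\cos\theta'-\cos\theta)\,d\eta\,d\zeta$. So $q$ is continuous, and
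$$q(0,0)=-\tfrac12\int Xk^*(0,\eta,\zeta)(1-\cos\zeta)\,d\eta\,d\zeta.$$
Direct differentiation gives
$$Xk^*(0,\eta,\zeta)=-\eta^2N^{-6}+2\eta^2\partial_\zeta(\zeta N^{-6}).$$
By scaling, $\int\eta^2N^{-6}\,d\eta=c|\zeta|^{-3/2}$ with $c>0$. Hence $\int Xk^*\,d\eta=-2c|\zeta|^{-3/2}$, and
$$q(0,0)=c\int(1-\cos\zeta)|\zeta|^{-3/2}\,d\zeta>0.\qquad∎$$

### 5.3. One corrugation

Let $J=[0,1]^2$ and $U=(-1,2)^2$. Take $\phi,a,g,e\in C_c^\infty(U)$, put $s=\nabla^\phi\phi$, and assume that $|s|,|a|\le1$. Let $S$ solve
$$S_y+\phi S_t=0,\qquad S(0,t)=t.$$
Then $S$ is smooth and $S_t>0$. For $r>0$ put
$$\theta_r=S/r^2,\qquad\phi_r=\phi+raS_t^{-1/2}\cos\theta_r,\qquad g_r=g+e\cos\theta_r.$$

**Lemma 5.2.** *As $r\to0$,*
$$\nabla^{\phi_r}\phi_r=s-a^2\sin\theta_r\cos\theta_r+o(1)\quad\text{uniformly on }U,\tag{5.4}$$
$$T_{\phi_r}g_r=T_\phi g+g\,A(s,a,\theta_r)+e\,B(s,a,\theta_r)+o(1)\quad\text{uniformly on }J.\tag{5.5}$$

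*Proof.* Formula (5.4) follows by differentiation, because $\partial_y+\phi\partial_t$ annihilates $\theta_r$.

For (5.5), constants may depend on the fixed smooth data. Fix $w\in J$ and a large $M$, and put $\rho=rS_t(w)^{-1/2}$. Split the kernel as $k=k^{M\rho}+(k-k^{M\rho})$. Let $w'$ and $w''$ be the points given by (5.1) for $\phi_r$ and $\phi$ respectively. The integrals extend over $\varrho\lesssim1$, and there $|w'-w''|\lesssim r$.

*Far part.* We have $\phi_r(w')-\phi_r(w)=\phi(w'')-\phi(w)+O(r)$, and both differences are $O(\varrho+r)$. So only the region $\varrho\gtrsim Mr$ matters. Replace the first difference by the second, and $g(w')$ by $g(w'')$. The cost is at most
$$C\int_{\varrho\gtrsim Mr}r\varrho^{-4}\,d\eta\,d\zeta\lesssim M^{-1}.$$
In the term containing $e\cos\theta_r$, integrate by parts in $\zeta$, using $\partial_\zeta\theta_r=S_t/r^2$. This bounds that term by $Cr^2\int_{\varrho\gtrsim Mr}\varrho^{-5}\lesssim M^{-2}$. The far part is therefore
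$$T_\phi^{M\rho}g(w)+O(M^{-1})=T_\phi g(w)+O(M^{-1})+o(1).$$

*Near part.* Substitute $(\rho\eta,\rho^2\zeta)$ for $(\eta,\zeta)$. The new variables satisfy $\varrho\lesssim M$. The function $S$ is constant along the characteristic through $w$, which has the form
$$v\mapsto\bigl(y+v,\ t+\phi(w)v+\tfrac12s(w)v^2+O(v^3)\bigr).$$
Also $\phi_r(w)-\phi(w)=\rho\,a(w)\cos\theta_r(w)$. Taylor's formula gives
$$\theta_r(w')=\theta'+O(r),\qquad\frac{\phi_r(w')-\phi_r(w)}\rho=x+O(r),\qquad g_r(w')=g(w)+e(w)\cos\theta'+O(r).$$
Here $\theta'$ and $x$ are given by (5.2), with parameters $s(w),a(w),\theta_r(w)$. The errors are measured in $C^2(\{\varrho\lesssim M\})$ and are uniform in $w$.

By (C), a small neighbourhood of the origin contributes uniformly little. Away from the origin, the integrands differ from the model integrands by $o(1)$. The near part is therefore
$$\mathrm{p.v.}\!\int(k-k^M)(x,\eta,\zeta)\bigl(g(w)+e(w)\cos\theta'\bigr)\,d\eta\,d\zeta+o(1).$$
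Let $r\to0$ and then $M\to\infty$, using Lemma 5.1. ∎

Suppose that $P(w,\theta)$ is continuous on $\overline U\times\mathbb R$, and periodic in $\theta$ with mean zero. Since $S_t>0$, the functions $P(\cdot,\theta_r)$ tend weakly to $0$ in $L^2$. In particular, for each fixed $F\in L^2$,
$$\|F+P(\cdot,\theta_r)\|_2^2=\|F\|_2^2+\|P(\cdot,\theta_r)\|_2^2+o(1).\tag{5.6}$$

### 5.4. Many corrugations

Fix an orthonormal basis $(u_i)$ of $L^2(J)$, and put $\|F\|_{\rm w}=\sum_i2^{-i}|\langle F,u_i\rangle|$. This norm metrizes weak convergence on bounded sets.

**Proposition 5.3.** *Let $\phi,\psi\in C_c^\infty(U)$ and $0<\varepsilon<1/2$. Suppose that $s=\nabla^\phi\phi$ satisfies $|s|\le1/2$. Then there are $\tilde\phi,g\in C_c^\infty(U)$ such that*
$$\|\tilde\phi-\phi\|_\infty<\varepsilon,\qquad\|\nabla^{\tilde\phi}\tilde\phi-s\|_\infty<\varepsilon,\qquad\|g\|_1<\varepsilon,$$
*and such that $F=T_{\tilde\phi}g-q(s,0)\psi$ satisfies $\|F\|_{\rm w}<\varepsilon$ and $\|F\|_{L^2(J)}\le C(\psi)$. The constant $C(\psi)$ depends only on $\psi$.*

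*Proof.* Choose smooth cutoffs $\vartheta$ and $\omega$ with values in $[0,1]$. The function $\vartheta\in C_c^\infty(U)$ equals $1$ on $J$. The function $\omega\in C_c^\infty(-\varepsilon/2,\varepsilon/2)$ satisfies $\omega(0)=1$. Take $M\ge1$ large, then an integer $\ell$ much larger, and put $\beta=(M/\ell)^{1/2}$.

Start from $\phi_0=\phi$ and $g_0=0$, and write $s_j=\nabla^{\phi_j}\phi_j$. For $0\le j<\ell$, obtain $\phi_{j+1},g_{j+1}$ from $\phi_j,g_j$ by Lemma 5.2, with
$$a=a_j=\beta\,\vartheta\,\omega(s_j-s),\qquad e=\beta\psi/M.$$
At each step we choose $r$ as small as needed. In particular, we arrange that $\|\phi_\ell-\phi\|_\infty<\varepsilon$.

The amplitude $a_j$ vanishes wherever $|s_j-s|\ge\varepsilon/2$. If $\beta^2<\varepsilon/4$, then (5.4) and induction give
$$|s_j-s|\le\frac\varepsilon2+\beta^2+\frac{j\varepsilon}{4\ell}<\varepsilon.$$
By (5.6), we can also arrange that
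$$\|s_j-s\|_2^2\lesssim j\beta^4\le M\beta^2,\qquad\|g_j\|_2^2\lesssim_\psi j\beta^2M^{-2}\le M^{-1}.\tag{5.7}$$
So $\|g_\ell\|_1<\varepsilon$ if $M$ is large.

On $J$ define
$$F_j=T_{\phi_j}g_j-\frac\psi\ell\sum_{i<j}\omega(s_i-s)\,q(s_i,a_i).$$
The $i$-th subtracted term is exactly $e\,\overline B(s_i,a_i)$. Hence (5.5) gives
$$F_{j+1}=F_j+g_jA+e\,(B-\overline B)+o(1),$$
where $A$ and $B$ are evaluated at $(s_j,a_j,\theta_r)$.

The added profile has mean zero in $\theta$. By Lemma 5.1 and (5.7), its $L^2$ norm is $O_\psi(\beta M^{-1/2})$. Using (5.6) and weak convergence, we can choose the successive values of $r$ so that
$$\|F_\ell\|_2^2\lesssim_\psi\ell\beta^2/M=1,\qquad\|F_\ell\|_{\rm w}<\varepsilon/2.$$

Finally, let $\ell\to\infty$ with $M$ fixed. Then $a_i\to0$, and $s_i\to s$ in $L^2$ by (5.7), both uniformly in $i$. So the subtracted term in $F_\ell$ tends to $q(s,0)\psi$ in $L^2(J)$. For large $\ell$, take $\tilde\phi=\phi_\ell$ and $g=g_\ell$. ∎

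### 5.5. Conclusion

Choose $s_0\in(0,1/2)$ small enough for §5.1, and so small that $q(s,0)>0$ for $|s|\le s_0$. Fix a countable subset of $C_c^\infty(U)$ that is dense in $L^2(J)$. Let $(\psi_i)_{i\ge1}$ list each of its members infinitely often.

Starting from $\phi_0=0$, apply Proposition 5.3 to $\phi_{i-1},\psi_i,\varepsilon_i$ to obtain $\phi_i,g_i$. We require $\sum\varepsilon_i<s_0$. After step $i$, choose $\delta_i$ such that
$$|T^{\delta_i}_{\phi_i}g_i-T_{\phi_i}g_i|<1/i\quad\text{on }J.$$
Then require all later $\varepsilon_j$ to be so small that the uniform limit $\phi=\lim\phi_j$ satisfies
$$|T^{\delta_i}_\phi g_i-T^{\delta_i}_{\phi_i}g_i|<1/i\quad\text{on }J.$$
This is possible because $k^{\delta_i}$ is continuous.

The intrinsic gradients converge uniformly to a function $s$ with $|s|\le s_0$. By §5.1, the graph of $\phi$ is intrinsic Lipschitz. It is also an intrinsic $C^1$ surface: by [ASV], this holds for any uniform limit of smooth functions whose intrinsic gradients converge uniformly.

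Suppose that $\Phi(J)$ is not removable. By (F1) and (F3), there is a nonzero $h\in L^\infty(J)$ such that $\nu=\Phi_*(h\,dw)$ satisfies $|\nu*k^\delta|\le C$ everywhere, uniformly in $\delta$. By Fubini's theorem,
$$\Bigl|\int_Jh\,T_\phi^{\delta_i}g_i\Bigr|=\Bigl|\int g_i\,(\nu*k^{\delta_i})\circ\Phi\Bigr|\le C\|g_i\|_1\longrightarrow0.$$
Along the indices for which $\psi_i$ equals a fixed $\psi$, the functions $T_\phi^{\delta_i}g_i$ converge weakly in $L^2(J)$ to $q(s,0)\psi$. Hence $\int_Jh\,q(s,0)\,\psi=0$ for a dense set of $\psi$. Since $q(s,0)>0$, we conclude that $h=0$, a contradiction. ∎
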